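\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb}
\usepackage{fullpage}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
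\newcommand{\Z}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bx}{\boxtimes}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\title[Centralizers and moduli of principal bundles]
{On centralizers and the singularities of \\ moduli spaces of principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group in characteristic $p>0$. Herpel showed
that all centralizers in $G$ are smooth exactly when $p$ is pretty good.
Centralizers reappear as automorphism groups of $G$-bundles, and in this role
they govern the singularities of the moduli space $\M_G$ of semistable
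$G$-bundles on a curve. We prove that $\M_G$ is strongly $F$-regular, hence
Cohen--Macaulay, and that its formation commutes with reduction modulo $p$,
whenever $p$ is good and $\pi_1(G)$ has no $p$-torsion. Conversely, for every
torsion prime there are curves for which $\M_G$ is not Cohen--Macaulay. The
question goes back to Mehta. The only cases left undecided are type $C_n$ in
characteristic $2$ and type $G_2$ in characteristic $3$.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and $G$
is a connected reductive group over $k$. Arguments about group actions often
carry over from characteristic zero once the stabilizers are known to be smooth.
For conjugation, Herpel \cite[Thm.\ 1.1]{He} found the exact range in which this
happens, extending work of Bate, Martin, R\"ohrle and Tange \cite{BMRT}.

\begin{thm*}
Every closed subgroup scheme of $G$ has a smooth centralizer if and only if $p$
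is pretty good for $G$.
\end{thm*}

One main reason to want smooth stabilizers is to describe quotients locally, as
in Luna's slice theorem (see \cite{BR}). For this purpose smoothness is only a
first step. The stabilizers of closed orbits are seldom linearly reductive, so
neither slices nor the Hochster--Roberts theorem are available in general.

The basic test case is the moduli space $\M_G(X)$ of semistable $G$-bundles on a
smooth connected projective curve $X$. In characteristic zero it is
Cohen--Macaulay with rational singularities. In his ICM address, Mehta
\cite[\S4]{Me} asked about its singularities in characteristic $p$, and whether it
is the specialization of the moduli space in characteristic zero. He noted that
for good $p$ a theorem of Hashimoto \cite{Ha} gives strong $F$-regularity at the
trivial bundle, and that the other points would require a study of the
automorphism groups of polystable bundles and of their slice representations.
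For vector bundles, where these groups are products of general linear groups, see
Mehta--Ramadas \cite{MR} and Venkata Balaji--Mehta \cite{VM}. Slices under a low
height assumption are constructed in \cite{BDP}.

Our main theorem treats all reductive groups.

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group over $k$.
\begin{itemize}
\item[(a)] Suppose that $p$ is good for $G$ and that $\pi_1(G)$ has no
$p$-torsion. Then $\M_G(X)$ is strongly $F$-regular, and in particular
Cohen--Macaulay, for every curve $X$.
\item[(b)] Suppose that $p$ is a torsion prime for $G$. Then $\M_G(X)$ is not
Cohen--Macaulay if $X$ has genus at least $2\dim G+3$ and $p$-rank at least $2$.
\end{itemize}
\end{thm}

The hypotheses of (a) and (b) are complementary, unless $p=2$ and $G$ has a factor
of type $C_n$ ($n\geq2$), or $p=3$ and $G$ has a factor of type $G_2$. We do not
decide the cases that this leaves over. For all other groups, $\M_G(X)$ is
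Cohen--Macaulay for all $X$ if and only if $p$ is not a torsion prime. For
instance, $\M_{E_8}(X)$ is always Cohen--Macaulay if $p\geq7$, and is not so for a
general curve of large genus if $p\leq5$.

Under the hypothesis of (a), we also prove that the moduli space commutes with
arbitrary base change (Theorem \ref{thm:basechange}). If $p$ is pretty good, we
obtain the same local model $H^1(X,\ad E)/\!\!/\Aut(E)$ as in characteristic zero
(Theorem \ref{thm:local}). Herpel's condition itself can be read off from the
moduli spaces of $G$ and of its dual group $G^\vee$:

\begin{corollary}\label{cor:dual}
Suppose that $G$ has no factor $C_2$ if $p=2$, and no factor $G_2$ if $p=3$. Then
all centralizers in $G$ are smooth if and only if $\M_G(X)$ and $\M_{G^\vee}(X)$
are Cohen--Macaulay for all curves $X$.
\end{corollary}

Here is the plan. Section \ref{sec:prelim} collects the tools. In Section
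\ref{sec:cent} we describe $\Lie(G)$ as a module for the centralizer of a
completely reducible subgroup; for exceptional groups this uses the
Liebeck--Seitz classification of maximal subgroups. In Section \ref{sec:regular}
we identify automorphism groups of bundles with such centralizers and compute the
local rings of $\M_G(X)$. Section \ref{sec:nonCM} constructs the bad points at
torsion primes and ends with the proof of Theorem \ref{thm:main}. Section
\ref{sec:base} deals with base change.

\section{Preliminaries}\label{sec:prelim}

We write $\g=\Lie(G)$, and $\Der(G)$ and $G_{\ad}$ for the derived and adjoint
groups.

\subsection{Conditions on the characteristic}\label{sec:primes}
Let $(X(T),\Phi,Y(T),\Phi^\vee)$ be the root datum of $G$, and put
$\pi_1(G)=Y(T)/\ZZ\Phi^\vee$. The prime $p$ is \emph{pretty good} if it is good and
neither $\pi_1(G)$ nor $\pi_1(G^\vee)=X(T)/\ZZ\Phi$ has $p$-torsion
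\cite[Lem.\ 2.12]{He}. It is a \emph{torsion prime} if $\pi_1(G)$ has $p$-torsion,
or if $\Phi$ has a component of type $B_n$ ($n\geq3$), $D_n$ ($n\geq4$) or $G_2$
with $p=2$, of type $F_4$, $E_6$ or $E_7$ with $p\leq3$, or of type $E_8$ with
$p\leq5$; see \cite{St}.

Let $p$ be pretty good. Besides the smoothness of centralizers, we use three facts.
\begin{itemize}
\item[(P1)] Let $G_i$ be the simple factors of $G_{\ad}$. Put $\hat\g_i=\gl_n$ if
$G_i=\PGL_n$, and $\hat\g_i=\Lie(G_i)$ otherwise. The $G_{\ad}$-modules $\g$ and
$\bigoplus\hat\g_i$ become isomorphic after adding trivial summands. Indeed, up to
separable isogenies and torus factors, $G$ is a product of general linear groups
and simple groups in very good characteristic \cite[Rem.\ 5.4]{He}.
\item[(P2)] The component group of a centralizer in $G$, or of the automorphism
group of a $G$-bundle on $X$, has order prime to $p$. Indeed, a Springer
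isomorphism \cite[Cor.\ 5.5]{He} takes a unipotent element $u$ of such a group to
a nilpotent element (or section) $\xi$, and the line $k\xi$ yields a curve in the
group joining $1$ to $u$. This argument is well known; cf.\ \cite{BCT}.
\item[(P3)] If $G$ is simple, adjoint and not of type $A$, there is an equivariant
morphism $\varphi:G\to\g$ with $\varphi(1)=0$ and $d\varphi_1=\mathrm{id}$ (cf.\
\cite[\S9]{BR}). For classical groups take $(x^2-x^{-2})/4$. For exceptional groups
compose $\Ad$ with the projection $\gl(\g)\to\g$ given by the Killing form.
\end{itemize}

\subsection{Good filtrations}
We refer to \cite[II.4, II.E]{Ja}. A module for a connected reductive group is
\emph{good} if it has a good filtration. A finite-dimensional module is
\emph{tilting} if it and its dual are good. Good modules have no higher
cohomology. They are closed under direct sums, summands, cokernels of injections
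and tensor products. In particular, if $V$ is tilting then so is $\Lambda^jV$ for
$j<p$. Goodness can be tested on the simply connected cover of the derived group,
and we pass to these covers without comment. A tilting module for $H_1\times H_2$
is a direct sum of outer tensor products $T_1\bx T_2$ of tilting modules. We need
two tests.
\begin{itemize}
\item[(T1)] A module whose composition factors are irreducible Weyl modules is
semisimple and tilting. This applies if its dominant weights lie in the closed
lowest alcove.
\item[(T2)] An $H_1\times H_2$-module which is semisimple for $H_1$ and tilting for
each factor is tilting. (Decompose it into $H_1$-isotypic components.)
\end{itemize}

A homomorphism $H\to G$ of connected reductive groups, or a subgroup $H$, is
\emph{Donkin} if good modules for the simply connected cover of $\Der(G)$ restrict
to good modules. Composites and products of Donkin homomorphisms are Donkin.

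\begin{lemma}\label{lem:donkin}
The following are Donkin:
\begin{itemize}
\item[(a)] Levi subgroups and diagonal embeddings;
\item[(b)] the subgroup $(G^\Gamma)^\circ$, where $\Gamma$ is a finite solvable
group of automorphisms of order prime to $p$;
\item[(c)] $H\to G$, if for each fundamental weight of $G$ some tilting module with
this highest weight restricts to a tilting module;
\item[(d)] $H\to\SL(V)$, if $V$ is a tilting $H$-module, $\dim V\leq9$ and $p\geq5$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is due to Donkin and Mathieu \cite[II.4.21, II.4.24]{Ja}. Part (b) is
\cite[Thm.\ VIII.5.15]{FS}, which builds on work of Brundan and van der Kallen. For
(c), each indecomposable tilting module is a summand of a tensor product of the
given ones, and each induced module has a finite left resolution by tilting
modules. For (d), apply (c) to $\Lambda^jV$ and $\Lambda^jV^*$ with $j\leq4$.
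\end{proof}

We call a finite-dimensional module $V$ \emph{admissible} if its symmetric algebra
$S(V)$ is good.

\begin{lemma}\label{lem:adm}
\begin{itemize}
\item[(a)] Admissibility passes to direct sums, to summands, to quotients by
trivial submodules, and to restrictions along Donkin homomorphisms.
\item[(b)] If $G=\GL_n$, or $G$ is simple and $p$ is very good, then $\g$ is
self-dual, tilting and admissible.
\item[(c)] If $p\geq5$ and $V,W$ are tilting of dimension at most $9$, then
$V\otimes W$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), use $S(V\oplus W)=S(V)\otimes S(W)$ and $S(V/kv)=S(V)/vS(V)$. Part (b) is
due to Andersen and Jantzen \cite[II.4.22]{Ja}. For (c), note that $V\otimes W$ is a
summand of $\gl(V\oplus W^*)$ and apply Lemma \ref{lem:donkin} (a), (d).
\end{proof}

\begin{thm}[Hashimoto \cite{Ha}]\label{thm:hash}
If $V$ is an admissible module for a connected reductive group $H$, then $S(V)^H$
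is strongly $F$-regular.
\end{thm}

\subsection{Complete reducibility}\label{sec:cr}
A subgroup of $G$ is \emph{$G$-irreducible} if it lies in no proper parabolic
subgroup. It is \emph{$G$-completely reducible} ($G$-cr) if it lies in a Levi factor
of each parabolic subgroup containing it. Connected $G$-irreducible subgroups of a
semisimple group are semisimple. We use the following from \cite[\S3]{BMR}. A
tuple in $G^n$ has a closed conjugacy class if and only if it generates a $G$-cr
subgroup. If $H$ is $G$-cr, then so are its normal subgroups, $C_G(H)$ and
$HC_G(H)^\circ$. Moreover $H$ is then irreducible in the centralizer of a maximal
torus of $C_G(H)$.

\subsection{Charts}\label{sec:charts}
The stack $\Bun_G$ of $G$-bundles on $X$ is smooth. A \emph{chart} is an open
substack $\U=[\Spec A/\GL_N]$ with $A$ finitely generated. We put $R=A^{\GL_N}$ and
write $\pi:\U\to\Spec R$. The moduli space $\M_G(X)$ is constructed by geometric
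invariant theory \cite{GLSS}. All we use is that the semistable bundles are covered
by charts, and that the corresponding schemes $\Spec R$ form an open cover of
$\M_G(X)$.

Let $E$ be a closed point of a chart. Its orbit is affine, so
$\Aut(E)^\circ_{\mathrm{red}}$ is reductive \cite{Ri}. Let $I\subseteq A$ be the
ideal of the orbit and $\m=I\cap R$. Write $\X_n=[\Spec(A/I^{n+1})/\GL_N]$, so that
$\X_0=B\Aut(E)$. We abbreviate $H^i(\GL_N,-)$ to $H^i(-)$.

We need van der Kallen's finiteness theorem \cite[Thm.\ 10.5]{vdK}: if $\GL_N$ acts
on an algebra $A$ of finite type over a noetherian ring, and $Q$ is a finitely
generated equivariant $A$-module, then each $H^i(Q)$ is a noetherian module over
$A^{\GL_N}$. The next lemma is the usual argument for the theorem on formal
functions (cf.\ \cite{AHL}).

\begin{lemma}\label{lem:rees}
\begin{itemize}
\item[(a)] Suppose that $H^i(I^n/I^{n+1})=0$ for all $i>0$, $n\geq0$. Then
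$H^i(A)_\m=0$ for $i>0$, and $\hat R_\m=\varprojlim H^0(\X_n,\OO)$.
\item[(b)] If a non-zero class in $H^1(\X_0,\OO)$ lifts to every $\X_n$, then
$H^1(A)_\m\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
The module $\bigoplus_nH^i(I^n)$ is finitely generated over the finitely generated
algebra $\bigoplus_nH^0(I^n)$, and $H^0(I^n)\subseteq\m$ for $n>0$. Hence, for fixed
$i,j,l$, the image of $H^i(I^n)\to H^i(I^j)$ lies in $\m^lH^i(I^j)$ for large $n$.

In (a) these maps are surjective for $i>0$, so $H^i(I^j)_\m=0$ by Nakayama's lemma.
It follows that $H^0(A/I^n)=R/H^0(I^n)$. The case $i=j=0$ above shows that the
ideals $H^0(I^n)$ define the $\m$-adic topology. In (b), the coboundary of the class
lies in $\bigcap_l\m^lH^2(I)$. So it vanishes in $H^2(I)_\m$, and the class comes
from $H^1(A)_\m$.
\end{proof}

\section{Reductive centralizers}\label{sec:cent}

In this section all subgroups are closed and reduced. We prove the following
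statement, which is the group-theoretic input for Theorem \ref{thm:main} (a).

\begin{thm}\label{thm:cent}
Let $G$ be simple, adjoint and not of type $A$, and let $p$ be good. Let
$\Gamma\subseteq G$ be $G$-cr, and put $H=C_G(\Gamma)^\circ$ and $D=C_G(H)$. Then
\[
\g\cong\bigoplus\nolimits_iT_i\bx Q_i
\]
as an $H\times D$-module, where each $T_i$ is tilting, and $T_i$ and $T_i^*$ are
admissible.
\end{thm}

The proof is given at the end of the section. Classical groups are easy. For
exceptional groups we argue by induction, which requires a more flexible setting.
Until the final proof we assume $p\geq5$, and $p\geq7$ if $E_8$ is involved.

\subsection{Dual pairs}

\begin{definition}
A \emph{dual pair} in a semisimple group $G$ is a pair of subgroups $(H,K)$ such that
$H=(G^\Lambda)^\circ$ for some group $\Lambda$ of automorphisms, $K=C_G(H)^\circ$, and
$J=HK$ is $G$-irreducible.
\end{definition}

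Connected fixed point groups correspond under central isogenies, so we may take $G$
adjoint. We always let $\Lambda$ be the group of all automorphisms fixing $H$
pointwise, and $Z$ the normal subgroup of $\Lambda$ that fixes $J$ pointwise. There
are two ways to reduce a dual pair.
\begin{itemize}
\item[(R1)] If $M$ is a connected $\Lambda$-stable subgroup containing $J$, then $M$
is semisimple and $(H,K)$ is a dual pair in $M$.
\item[(R2)] The projections $(H_i,K_i)$ to the simple factors $G_i$ are dual pairs.
We have $K=\prod K_i$, and $H$ is embedded in $\prod H_i$ diagonally along each
$\Lambda$-orbit of factors. So $J$ is Donkin in $\prod H_iK_i$.
\end{itemize}

\begin{lemma}\label{lem:Z}
Let $G$ be simple and adjoint. The group of automorphisms fixing a connected
$G$-irreducible subgroup pointwise is finite. Its order involves only the primes $2$
and $3$, and also $5$ if $G=E_8$.
\end{lemma}

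\begin{proof}
The group contains no non-trivial torus. By the Borel--Tits theorem it contains no
non-trivial unipotent element of $G$. An element of $G$ of prime order $\ell$ in it
has a semisimple connected centralizer, so $\ell$ is a coefficient of the highest
root. Finally, the outer automorphism group embeds in $\mathrm{Sym}_3$.
\end{proof}

Call a dual pair in a simple group \emph{primitive} if $\Lambda$ normalizes no
non-trivial solvable subgroup of $Z$. If the pair is not primitive, then Lemma
\ref{lem:donkin} (b) provides a proper Donkin subgroup to which (R1) applies. By
Burnside's $p^aq^b$ theorem, a primitive pair has $Z=1$, unless $G=E_8$ and $Z$ has an
element of order $5$.

We use the following form of \cite[Thm.\ 1]{LS}.

\begin{thm}[Liebeck--Seitz]\label{thm:LS}
Let $G$ be simple, adjoint and exceptional, with $p$ good. Let $M$ be maximal among
the proper connected subgroups stable under some group of automorphisms. Then one of
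the following holds:
\begin{itemize}
\item[(a)] $M$ is parabolic, or reductive of maximal rank;
\item[(b)] $M$ is $D_4\subseteq E_7$, with normalizer $(2^2\times D_4).\mathrm{Sym}_3$,
or one of the subgroups $F_4,C_4\subseteq E_6$;
\item[(c)] $M$ is $A_1\subseteq E_8$, with normalizer $A_1\times\mathrm{Sym}_5$;
\item[(d)] $M$ is a maximal connected subgroup which is simple of rank at most $2$;
\item[(e)] $M$ is one of the subgroups in the upper part of Table \ref{tab}, or
$A_1G_2G_2\subseteq G_2F_4\subseteq E_8$.
\end{itemize}
\end{thm}

The characters in Table \ref{tab} are the classical branching rules; see
\cite[\S10]{LS}. The last two rows follow from the others by using
$\Sp_2\otimes\SO_3\subseteq C_3$ and $A_1G_2\subseteq F_4$. We write $[a]$ and $[a,b]$
for the Weyl characters of $A_1$ and $A_1A_1$ with these highest weights. Other Weyl
characters are denoted by their dimensions, and $14'$ is the one of highest weight
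$\omega_3$ for $C_3$.

\begin{table}[ht]
\begin{tabular}{lll}
$G$ & subgroup & characters \\ \hline
$F_4$ & $A_1G_2$ & $26=[2]\bx7+[4]$ \\
$E_6$ & $A_2G_2$ & $27=3\bx7+6^*$ \\
$E_7$ & $A_1A_1$ & $56=[2,5]+[4,1]+[6,3]$ \\
 & & $133=[2,8]+[4,6]+[6,4]+[2,4]+[4,2]+[2,0]+[0,2]$ \\
$E_7$ & $A_1G_2$ & $56=[1]\bx14+[3]\bx7$,\quad $133=[2]+14+[4]\bx7+[2]\bx27$ \\
$E_7$ & $A_1F_4$ & $56=[1]\bx26+[3]$,\quad $133=[2]+52+[2]\bx26$ \\
$E_7$ & $G_2C_3$ & $56=7\bx6+1\bx14'$,\quad $133=14\bx1+1\bx21+7\bx14$ \\
$E_8$ & $A_1A_2$ & $248=[2]+8+[6]\bx8+[4]\bx(10+10^*)+[2]\bx27$ \\
$E_8$ & $G_2F_4$ & $248=14+52+7\bx26$ \\ \hline
$E_7$ & $A_1A_1G_2$ & $56=[1,2]\bx7+[1,4]+[3,0]$ \\
 & & $133=[2,0]+[0,2]+[2,4]+14+[0,4]\bx7+[2,2]\bx7$ \\
$E_8$ & $A_1G_2G_2$ & $248=[2]+14\bx1+1\bx14+[4]\bx(7\bx1+1\bx7)+[2]\bx7\bx7$ \\ \hline
\end{tabular}
\medskip
\caption{Branching rules}\label{tab}
\end{table}

Call a simple group \emph{small} if it has type $G_2$, $F_4$, $E_6$, $A_n$ ($n\leq8$) or
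$C_n$ ($n\leq4$), or is orthogonal with natural module of dimension at most $12$ (at
most $16$ if $p\geq7$). Every proper simple subgroup of a small group, of $E_7$ or of
$E_8$ is small, except for the subsystem subgroups $E_7$ of $E_8$. This follows by
induction from Theorem \ref{thm:LS} and the minimal dimensions of representations.

\begin{lemma}\label{lem:prim}
Let $(H,K)$ be a primitive dual pair in a simple group $G$ which is small or of type
$E_7$ or $E_8$. Then either $J$ is Donkin in $G$, or $Z=1$, both $H$ and $K$ are
non-trivial, and $J$ lies in a $\Lambda$-stable subgroup as in Theorem \ref{thm:LS} (e).
\end{lemma}

\begin{proof}
We may assume $J\neq G$. Then $H\neq1$. If $Z=1$, we also have $K\neq1$, since $K=1$
gives $\Lambda=Z=1$ and $H=G$. We proceed in $3$ steps.

1. Let $G$ be classical with natural module $V$. Here $Z=1$. The $J$-module $V$ is
irreducible. This is clear in type $A$. In the other types, $V$ is an orthogonal sum of
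irreducible submodules, and a sign change would give an element of $Z$. So
$V=V_1\otimes V_2$, with $H$ acting on $V_1$ and $K$ on $V_2$.

Type $D_4$ does not occur. Indeed, $J$ would lie in $\Sp_2\otimes\Sp_4$, which is
reducible on a half-spin module, and the previous argument applies to that module too.
In types $B$, $C$, $D$, the group $\Lambda$ is thus the image of the isometry group of
$V_2$, and $H,K$ are the connected isometry groups of $V_1,V_2$. In type $A$ we have
$K=\PGL(V_2)$, and $H$ is $\PGL(V_1)$ or the connected fixed point group of an
involution of it. In all cases $V$ is tilting for $J$. Hence so are $\Lambda^jV$ and
its dual for $j<p$. As $G$ is small, this covers all fundamental weights except those
of spin modules.

The orthogonal cases are $\SO_3\otimes\SO_3$, $\SO_3\otimes\SO_4$ and $\Sp_2\otimes\Sp_6$,
and for $p\geq7$ also $\SO_3\otimes\SO_5$, $\SO_4\otimes\SO_4$, $\Sp_4\otimes\Sp_4$ and
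$\Sp_2\otimes\Sp_8$. Consider a simple factor acting on $V_1$, with Coxeter number $h$
and highest short root $\alpha_0$. The weights of $\alpha_0^\vee$ on the spin modules
are at most $\dim V_2$, and at most $\frac12\dim V_2$ if the factor is $\Sp(V_1)=\Sp_2$.
Adding $h-1$ gives a number at most $p$, except possibly for the factors $\Sp_6$ and
$\Sp_8$. The same holds with $V_1$ and $V_2$ interchanged. So (T1) applies to all other
factors. For $\Sp_2\otimes\Sp(V_2)$, the full spin module restricts to $\Sp(V_2)$ as the
exterior algebra $\Lambda V_2$, which is tilting by Lemma \ref{lem:donkin} (b), and (T2)
applies. Now $J$ is Donkin by Lemma \ref{lem:donkin} (c).

2. Let $G$ be exceptional and $Z=1$. Choose $M$ maximal among the proper connected
$\Lambda$-stable subgroups containing $J$. It is semisimple. In cases (a)--(c) of Theorem
\ref{thm:LS}, it is fixed pointwise by a non-trivial automorphism, contradicting $Z=1$.
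In case (d), $J$ would be a subgroup $A_1A_1$ of maximal rank in $M$. Such a group has a
non-trivial center, again contradicting $Z=1$. So we are in case (e).

3. Let $G=E_8$, and let $\sigma\in Z$ have order $5$. Choose $M$ as in step 2. It does
not have maximal rank, since otherwise its center would contradict primitivity. So $M$ has
at most three simple factors. Each is normalized by $\sigma$, and hence centralized by it
(Lemma \ref{lem:Z}). Thus $M\subseteq C_G(\sigma)^\circ=A_4A_4$, which leaves only case
(c). There $J=M$, and $M$ is embedded in $A_4A_4$ by the module $[4]$ on both factors
\cite[Lem.\ 1.5]{LS90}. It is Donkin by Lemma \ref{lem:donkin} (b), (d).
\end{proof}

\begin{lemma}\label{lem:small}
If all simple factors of $G$ are small, then $J$ is Donkin in $G$ for every dual pair.
\end{lemma}

\begin{proof}
We use induction on $\dim G$. By (R1) and (R2) we may assume that $G$ is simple and the
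pair is primitive. By Lemma \ref{lem:prim} and induction, it remains to show that
$A_1G_2\subseteq F_4$ and $A_2G_2\subseteq E_6$ are Donkin. The module $V=26$, resp.\ $27$,
is tilting for these subgroups by (T1). Its trace form is non-degenerate, as the Dynkin
index is $6$, so $\g$ is a summand of $V\otimes V^*$. Each fundamental weight is the highest
weight of $\Lambda^jV$, $\Lambda^jV^*$ or $\Lambda^j\g$ for some $j\leq3$. Now use Lemma
\ref{lem:donkin} (c).
\end{proof}

\begin{lemma}\label{lem:large}
Let $G$ be $E_7$ or $E_8$, and let $(H,K)$ be a primitive dual pair. Then $\g$ is tilting
for $J$ and admissible for $H$. If $G=E_7$ and $p\geq7$, then also $56$ is tilting for $J$,
and $56\bx[1]$ is admissible for $H\times\SL_2$.
\end{lemma}

\begin{proof}
If $J$ is Donkin, this follows from Lemma \ref{lem:adm}, because $56\bx[1]$ is a summand
of $\Lie(E_8)$ for the Donkin subgroup $E_7A_1$. So let $J\subseteq M$ be as in the second
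alternative of Lemma \ref{lem:prim}. By Lemma \ref{lem:small}, $J$ is Donkin in $M$.

1. We show that the modules are tilting for $M$. By (T1) this holds for $248$ and for
$56$, except for $56$ when $M=A_1A_1$ and $p=5$. Whenever $56$ is tilting, so is its
adjoint companion $133$, which is a summand of $56\otimes56$ (the Dynkin index is $12$). In
the remaining case, both factors have weights at most $8=2p-2$ on $\g$. So $\g$ is tilting
for each factor, by Seitz's theorem \cite[Thm.\ 1.1]{Se}. The summand of $\g$ in the
Steinberg block of the second factor has character $[6,4]+[2,4]$ and is semisimple for
that factor. On its complement the first factor has weights at most $4$, so it acts
semisimply. Now apply (T2) to both summands.

2. We shrink $M$. Since $Z=1$, each simple factor $M_i$ of $M$ is adjoint, and $H_iK_i$
has trivial centralizer in it. Suppose $H_i\neq1\neq K_i$. This is impossible in $A_1$,
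$A_2$ and $G_2$. By the proof of Lemma \ref{lem:prim}, $H_iK_i$ equals $\Sp_2\otimes\SO_3$ if
$M_i=C_3$, and lies in a $\Lambda$-stable $A_1G_2$ if $M_i=F_4$. Replace $M_i$ by this
subgroup. Then $M$ is one of the groups in Table \ref{tab}, the modules remain tilting, and
$M=H^+\times K$, where $H^+$ is a proper product of simple factors. By Lemma
\ref{lem:small}, $H$ is Donkin in $H^+$. So it suffices to prove admissibility for $H^+$.

3. The restrictions to $H^+$ are tilting, so Table \ref{tab} determines them. For $A_1$,
the indecomposable tilting modules of highest weight at most $8$ are summands of products
$[a]\otimes[b]$ with $a,b\leq4$. Those occurring for $G_2$, $C_3$ and $A_2$ are summands of
the modules $7$, $6$, $8$ or their tensor squares, except for $14'$. Going through the
table, we find that each indecomposable summand of $\g$, or of $56\bx[1]$, is covered by
Lemma \ref{lem:adm} (c). (For example, $[2]\bx7\bx[1]$ is the tensor product of $7$ and the
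$6$-dimensional module $[2]\bx[1]$.) The only exceptions are
\[
26,\ 52,\ 26\bx[1]\ \text{ for }F_4,\qquad 14\bx[1]\ \text{ for }G_2,\qquad
14'\bx[1]\ \text{ for }C_3 .
\]
The subgroups $F_4\subseteq E_6$, $G_2\subseteq\SL_7$ and $C_3\subseteq\SL_6$ are Donkin.
The exceptions are summands of the restrictions of $\Lie(E_6)$, $27\bx[1]$,
$\Lambda^2k^7\bx[1]$ and $\Lambda^3k^6\bx[1]$. The last three are needed only for $p\geq7$,
and are summands of the adjoint module for the subgroups $E_6A_1\subseteq E_8$,
$A_6A_1\subseteq E_8$ and $A_5A_1\subseteq E_6$. So all of them are admissible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cent}}
Put $K=D^\circ$ and $J=HK$. It suffices to show that $\g$ is admissible for $H$ and is a
sum of outer tensor products for $H\times K$. Indeed, $\g$ is self-dual, so it is then
tilting for $H$. By (P2), it is a summand of the module induced from $H\times K$ to
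$H\times D$. Outer tensor products of indecomposable modules are indecomposable, so the
theorem follows from the Krull--Schmidt theorem.

Let $G$ be classical with natural module $V$. Here $p$ is any odd prime, and $V$ is
semisimple for the preimage of $\Gamma$ \cite[\S3]{BMR}. So $H$ is, up to isogeny, a
product of groups $\GL(U)$, $\SO(U)$ and $\Sp(U)$, and $V$ is a sum of their natural
modules and their duals. Therefore $H\to\SL(V)$ is Donkin, and $\gl(V)$ is admissible.
Since $V$ is semisimple for $H$, it is a sum of outer tensor products. The same then
holds for $\gl(V)$ and for its summand $\g$.

Let $G$ be exceptional. We show that $\g$ is tilting for $J$ and admissible for $H$. We
have $H=C_G(D)^\circ$. By Section \ref{sec:cr}, $J$ is $G$-cr and is irreducible in the
$D$-stable Levi subgroup $L=C_G(Z(J)^\circ)$. So $(\Der H,\Der K)$ is a dual pair in
$\Der L$. Let $G_1$ be a Donkin subgroup of $G$ of minimal dimension in which it is a dual
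pair. If the factors of $G_1$ are small, then $J$ is Donkin in $G$ by Lemma
\ref{lem:small}, and we are done. Otherwise $G_1$ is $E_8$, $E_7$ or $E_7A_1$, and by
minimality the pair induced on the large factor is primitive. If $G_1=G$, apply Lemma
\ref{lem:large}. If not, then $G=E_8$ and $p\geq7$. In this case
$\g=133\oplus(56\bx[1])\oplus[2]$ for $E_7A_1$, and the projections of $\Der H$ and
$\Der K$ to $A_1$ are trivial or surjective. So Lemma \ref{lem:large} applies again. \qed

\section{$F$-regular moduli spaces}\label{sec:regular}

Our aim is the following theorem. It applies to any chart, whether or not it consists
of semistable bundles.

\begin{thm}\label{thm:local}
Suppose that $p$ is good for $G$ and that $\pi_1(G)$ has no $p$-torsion. Let
$[\Spec A/\GL_N]$ be a chart of $\Bun_G$. Then $H^i(\GL_N,A)=0$ for $i>0$, and
$R=A^{\GL_N}$ is strongly $F$-regular. If $p$ is pretty good, then at each closed point
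$E$ the ring $\hat R_\m$ is isomorphic to the completed local ring of
$H^1(X,\ad E)/\!\!/\Aut(E)$ at the origin.
\end{thm}

\subsection{Automorphism groups as centralizers}
We first need a retraction onto closed conjugacy classes of tuples. For $\GL_n$,
compare Martin \cite{Ma}.

\begin{lemma}\label{lem:retract}
Let $G$ be as in Theorem \ref{thm:cent}. Suppose that $y\in G^n$ has a closed class, and
put $C=C_G(y)$. Then the reduced fibre of $G^n\to G^n/\!\!/G$ through $y$ admits a
$G$-morphism to $G/C$.
\end{lemma}

\begin{proof}
The group $C$ is smooth by Herpel's theorem. So the tangent space to the class is the
image of $\partial:\g\to\g^n$, $\xi\mapsto(\xi-\Ad(y_i)\xi)_i$. Apply Theorem
\ref{thm:cent} to the subgroup generated by the $y_i$. As $y_i\in D=C_G(C^\circ)$, the map
$\partial$ has the form $\bigoplus\mathrm{id}_{T_j}\otimes\partial_j$. Hence its image has
a $C^\circ$-stable complement. By (P2) and averaging, it has a $C$-stable complement $W$.

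The map $z\mapsto(\varphi(z_iy_i^{-1}))_i$ given by (P3) is $C$-equivariant and \'etale at
$y$. The preimage of $W$ therefore contains a smooth irreducible $C$-stable affine open
neighbourhood $\Sigma$ of $y$, and $\Sigma$ is transversal to the class. The map
$G\times^C\Sigma\to G^n$ is \'etale along the closed orbit $G/C$ and takes it isomorphically
to the class of $y$. By Luna's fundamental lemma \cite[Thm.\ 6.2]{BR}, it is, near this
orbit, the pullback of an \'etale map of quotients. So the fibre through $y$ embeds
equivariantly in $G\times^C\Sigma$, which maps to $G/C$.
\end{proof}

\begin{lemma}\label{lem:aut}
Let $p$ be pretty good for $G$. Let $E$ be a $G$-bundle such that $H=\Aut(E)$ has reductive
$H^\circ_{\mathrm{red}}$. Then $H$ is smooth, and $H/\Der(H^\circ)$ is linearly reductive. The
$H^\circ$-modules $\h=H^0(X,\ad E)$ and $\mathcal N=H^1(X,\ad E)$ are tilting, and
$\mathcal N^*$ is admissible.
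\end{lemma}

\begin{proof}
The assertions may be checked after extending $k$, so we assume that $k$ is not algebraic
over $\mathbb F_p$. Once $H$ is smooth, the second assertion follows from (P2).

1. Let $G$ be simple, adjoint and not of type $A$. The map $\varphi$ identifies the formal
neighbourhoods of the identity section of $E\times^GG$ and of the zero section of $\ad E$.
Hence it identifies the completion of $H$ with that of $H^0(X,\ad E)$, and $H$ is smooth.

Choose a tuple $a\in(H^\circ)^n$ generating a dense subgroup, and view it as a section of
$E\times^GG^n$. The induced map $X\to G^n/\!\!/G$ is constant. Let $y$ be a point with closed
class in the corresponding fibre, and put $C=C_G(y)$. By Lemma \ref{lem:retract}, $E$ has a
reduction $E_C$ to $C$. Consequently $C_G(C)$ is a subgroup of $H$.

We claim that $C_G(C)^\circ=H^\circ$. Evaluate $a$ at a point of $X$. By the Hilbert--Mumford
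theorem, a conjugate of $y$ is the limit of this tuple under a cocharacter. Taking limits
gives a homomorphism $H^\circ\to G$ which, after conjugation, sends $a$ to $y$. Its image thus
lies in $C_G(C)$. Its kernel contains no non-trivial semisimple element, since the eigenvalues
of an automorphism of $\ad E$ are constant along $X$ and are unchanged in the limit. As
$H^\circ$ is reductive, the kernel is finite. This proves the claim.

Now $C$ is $G$-cr and centralizes $C_G(C)^\circ$. Theorem \ref{thm:cent} with $\Gamma=C$ gives
an $H^\circ$-equivariant decomposition $\ad E=\bigoplus T_i\otimes(E_C\times^CQ_i)$. So each
$H^j(X,\ad E)$ is a direct sum of copies of the $T_i$.

2. Let $G$ be arbitrary, and let $E_i$ be the bundles induced for the simple factors $G_i$ of
$G_{\ad}$. Let $\tilde G_i$ be the simply connected cover of $G_i$, and $\tilde H_i$ the group
of sections of the twist of $\tilde G_i$ by $E_i$. The map
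$Z(G)^\circ\times\prod\tilde H_i\to H$ has finite kernel and cokernel, because $\prod\tilde
G_i\to\Der(G)$ is an \'etale isogeny. So the reduced identity component of each $\tilde H_i$ is
reductive, and the product of their derived groups covers $\Der(H^\circ_{\mathrm{red}})$.

If $G_i$ is not of type $A$, then $\tilde G_i\to G_i$ is \'etale and step 1 applies to $E_i$. If
$G_i=\PGL_n$, then $E_i$ comes from a vector bundle $V$, and $\tilde H_i$ consists of the
automorphisms of $V$ of determinant one. The algebra $\End(V)$ is semisimple, since its radical
would give a connected normal unipotent subgroup. Thus $V=\bigoplus U_a\otimes W_a$, where the
$U_a$ are vector spaces and $\End(V)=\prod\End(U_a)$. The derived group is $\prod\SL(U_a)$, and
the cohomology of $\mathcal{E}nd(V)$ is a sum of modules $\Hom(U_a,U_b)$. These are tilting and
admissible. By (P1), the assertions on $\h$ and $\mathcal N$ follow.

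Finally, $\dim\tilde H_i=h^0(E_i\times^{G_i}\hat\g_i)-\epsilon_i$, where $\epsilon_i=1$ in type
$A$ and $\epsilon_i=0$ otherwise. By (P1) we obtain
$h^0(\ad E)=\dim Z(G)+\sum\dim\tilde H_i=\dim H$. So $H$ is smooth.
\end{proof}

\subsection{Local rings}
The next lemma is the deformation argument of Alper, Hall and Rydh \cite{AHR}, with good
filtrations in place of linear reductivity.

\begin{lemma}\label{lem:linear}
In the situation of Lemma \ref{lem:aut}, let $\X_n$ be the $n$th infinitesimal neighbourhood
of $BH$ in $\Bun_G$. Let $B_n$ be the quotient of $S(\mathcal N^*)$ by the terms of degree
greater than $n$. Then there are compatible isomorphisms $\X_n\cong[\Spec B_n/H]$.
\end{lemma}

\begin{proof}
Both $BH$ and $\Bun_G$ are smooth, so the ideal of $\X_{n-1}$ in $\X_n$ is $S^n(\mathcal N^*)$.
By Lemma \ref{lem:aut}, an $H$-module that is good for $H^\circ$ has no higher cohomology. In
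particular $H^2(H,\h\otimes S^n\mathcal N^*)=0$, so the universal $H$-torsor on $\X_0$ extends
successively to all $\X_n$. Its total space is a thickening of $\Spec k$, hence the spectrum of
a local artinian $H$-algebra $B_n'$ with associated graded algebra $B_n$. Since
$H^1(H,\mathcal N\otimes S^n\mathcal N^*)=0$, the inclusion $\mathcal N^*\subseteq B_1'$ lifts
successively to equivariant maps $\mathcal N^*\to B_n'$. These induce isomorphisms
$B_n\to B_n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix a closed point $E$ of the chart. If $p$ is pretty good, then Lemmas \ref{lem:aut},
\ref{lem:linear} and \ref{lem:rees} (a) give the vanishing at $\m$ and the description of
$\hat R_\m$. We now treat the general case in $3$ steps.

1. Put $G'=(G\times T)/Z(G)$, where $T$ is a maximal torus. This group has the same derived
group as $G$, and its center is a torus. So $p$ is pretty good for $G'$. Let $T'=G'/G$, a
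torus of rank $s$ say. Let $E'$ be the induced $G'$-bundle and $H=\Aut(E')$. Since $Z(G')$
surjects onto $T'$, we have $\Aut(E)=\ker(H\to T')$ and $H=Z(G')\Aut(E)$. Thus Lemmas
\ref{lem:aut} and \ref{lem:linear} apply to $E'$, and we use their notation for it.

The morphism $\Bun_{G'}\to\Bun_{T'}\to\Pic(X)^s$ is smooth. Let $\Y$ be its fibre over the
origin. Then $\Bun_G\to\Y$ is a $T'$-torsor, and the preimage of $BH$ is $B\Aut(E)$. Local
parameters on $\Pic(X)^s$ pull back to invariants in $\varprojlim B_n$ with linearly
independent linear terms. Let $\bar B_n$ be the quotient of $B_n$ by these invariants. The
$n$th neighbourhood of $BH$ in $\Y$ is $\Y_n=[\Spec\bar B_n/H]$. The associated graded algebra
of $\bar B=\varprojlim\bar B_n$ is $S(W)$, where $W$ is a quotient of $\mathcal N^*$ by a
trivial submodule. By Lemma \ref{lem:adm} (a), $W$ is admissible.

2. The $n$th neighbourhood $\X_n$ of $E$ in $\Bun_G$ is a $T'$-torsor over $\Y_n$. The direct
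image of its structure sheaf is a sum of line bundles indexed by the characters $\chi$ of $T'$.
The central torus $Z(G')\subseteq H$ acts trivially on $\bar B_n$, and non-trivially on the
summands with $\chi\neq0$. So only $\chi=0$ contributes to cohomology, and we get
\[
H^i(I^n/I^{n+1})=H^i(H,S^nW)=0\quad(i>0),\qquad H^0(\X_n,\OO)=\bar B_n^H .
\]
By Lemma \ref{lem:rees} (a), $H^i(A)_\m=0$ for $i>0$, and $\hat R_\m=\bar B^H$. Since $\m$ is an
arbitrary maximal ideal of $R$, the vanishing statement follows.

3. Let $H_1=\Der(H^\circ)$ and $R_1=\varprojlim\bar B_n^{H_1}$. As $S(W)$ is good, $R_1$ is a
complete filtered ring with associated graded ring $S(W)^{H_1}$. This graded ring is strongly
$F$-regular by Theorem \ref{thm:hash}. It is factorial because $H_1$ is connected and
semisimple. Being also Cohen--Macaulay, it is Gorenstein.

The extended Rees algebra $\mathcal R\subseteq R_1[t,t^{-1}]$ is finitely generated over the
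complete noetherian local ring $R_1$, and $\mathcal R/t\mathcal R=S(W)^{H_1}$. The Gorenstein
property and $F$-rationality lift from the quotient by a non-zero divisor, and for $F$-finite
Gorenstein rings $F$-rationality is equivalent to strong $F$-regularity \cite[\S4]{HH94},
\cite[Thm.\ 3.1]{HH89}. So $\mathcal R$ is strongly $F$-regular at its homogeneous maximal
ideal. One of the further localizations is the local ring of $R_1[t,t^{-1}]$ at the extended
maximal ideal, which is faithfully flat over $R_1$. Hence $R_1$ is strongly $F$-regular.
Finally, $H/H_1$ is linearly reductive, so $\hat R_\m=R_1^{H/H_1}$ is a direct summand of $R_1$.
Therefore $\hat R_\m$ and $R_\m$ are strongly $F$-regular \cite[Thm.\ 3.1]{HH89}.
\end{proof}

\section{Moduli spaces that are not Cohen--Macaulay}\label{sec:nonCM}

In this section $G$ is arbitrary and $X$ has genus $g$. Put $d=\dim G_{\ad}$ and $z=\dim Z(G)$.
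We show that an automorphism group with a quotient of order $p$ forces a failure of depth.
This mechanism is familiar from modular invariant theory of finite groups \cite{ES}. Such a
quotient can arise because the Jacobian, unlike the multiplicative group, has points of
order $p$.

\begin{example}\label{ex:bundle}
Suppose that $p$ is a torsion prime and that $X$ has $p$-rank at least $2$. We construct a
semistable bundle $E$, closed in the stack of semistable bundles, with a surjection
$\Aut(E)\to\ZZ/p\ZZ$.

By Steinberg \cite[Thm.\ 2.28]{St}, the complex group with the root datum of $G$ contains an
elementary abelian $p$-subgroup of rank $r\leq2$ with disconnected centralizer. Take $r$
minimal. The subgroup is then generated by an element $s$ and a subgroup with connected
centralizer $L\ni s$. So it lies in a maximal torus. The component group of its centralizer
$C_L(s)$ is abelian of exponent $p$ \cite[\S2]{St}.

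This subgroup corresponds to a quotient $X(T)\to(\ZZ/p\ZZ)^r$. Over $k$, the same quotient
defines a subgroup scheme $\mu\cong\mu_p^r$ of $T$. The centralizer $C_G(\mu)$ is smooth. Its
component group is the group of Weyl group elements acting trivially on $X(\mu)$, modulo the
reflections in roots that vanish on $\mu$. So it is the same as over $\mathbb C$, and it
surjects onto $\ZZ/p\ZZ$.

Choose an injection $X(\mu)\to\Pic^0(X)$, $\chi\mapsto L_\chi$. Let $E_\mu$ be the corresponding
$\mu$-torsor and $E$ the induced $G$-bundle. All global functions on $E_\mu$ are constant, so
$\Aut(E)=C_G(\mu)$.

Consider a reduction $E_P$ of $E$ to a parabolic subgroup. The anticanonical embedding
$G/P\subseteq\mathbb P(V)$ turns it into a line subbundle of $E\times^GV$, which is a direct sum
of line bundles $L_\chi$. Hence $\deg(E_P\times^P\g/\p)\geq0$, and $E$ is semistable. If the
degree is zero, the line subbundle is a constant line in an isotypic summand. The reduction is
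then induced by a parabolic subgroup containing $\mu$. As $\mu$ is linearly reductive, it lies in
a Levi factor, so the associated Levi bundle induces $E$ again.

By the Hilbert--Mumford theorem and \cite[Lem.\ 1.13]{Hei}, any specialization of a bundle to a
closed point of a chart is obtained by passing to the Levi bundle of a parabolic reduction. If
the limit is semistable, the degree above is zero, as one sees by also considering the opposite
parabolic. So $E$ is closed.
\end{example}

Let $\U$ be a connected chart of semistable bundles containing $E$. The bundle
$E\times^G\Lie(G_{\ad})$ is a sum of line bundles of degree zero, so it is semistable. Since $E$
is closed, we may shrink $\Spec R$ so that the same holds for all bundles in $\U$. Let
$\Z\subseteq\U$ be the set of points that are not closed or whose automorphism group scheme is
larger than $Z(G)$. It is constructible and is a union of fibres of $\pi$.

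\begin{lemma}\label{lem:codim}
The codimension of $\Z$ in $\U$ is at least $g-d$. If $g>d$, the codimension of $\pi(\Z)$ in
$\Spec R$ is at least $g-2d$.
\end{lemma}

\begin{proof}
We have $\dim\U=(g-1)\dim G$. As in Example \ref{ex:bundle}, a non-closed point has a reduction
to a proper parabolic subgroup $P$ with $\deg(E_P\times^P\g/\p)=0$. By Riemann--Roch these
$P$-bundles form a stack of dimension $(g-1)\dim P$. So such points have codimension at least
$g-1$.

For the other points of $\Z$, the induced $G_{\ad}$-bundle $F$ has a non-trivial automorphism $u$
or a non-zero section $u$ of $\ad F$. The non-empty fibres of $\Bun_G\to\Bun_{G_{\ad}}$ all have
the same dimension, so we may count in $\Bun_{G_{\ad}}$. Deformations of a pair $(F,u)$ are
governed by the complex $\delta:\ad F\to\ad F$, where $\delta=\Ad(u)-1$, resp.\ $\delta=\ad(u)$. We
have $\delta\neq0$ because the group is adjoint. The Euler characteristic of the complex is zero.
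So the stack of pairs has dimension at most
\[
\mathbb h^1-\mathbb h^0=\mathbb h^2=h^1(\coker\delta),
\]
where $\mathbb h^i$ is the dimension of the $i$th hypercohomology group. Now $\coker\delta$ is a
semistable bundle of degree zero and of some rank $e\leq d-1$. Thus
$h^1(\coker\delta)\leq e(g-1)+e\leq(d-1)g$. Comparing with $\dim\Bun_{G_{\ad}}=d(g-1)$ gives the
first assertion.

Outside $\Z$, each fibre of $\pi$ is a single point with stabilizer $Z(G)$. So
$\dim R=\dim\U+z$. All stabilizers have dimension at most $z+d$, since $h^0(\ad F)\leq d$.
Therefore $\dim\pi(\Z)\leq\dim\Z+z+d\leq\dim R-(g-2d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (a) follows from Theorem \ref{thm:local}. For (b), let $E$ and $\U$ be as above.

The surjection $\Aut(E)\to\ZZ/p\ZZ$ defines an \'etale torsor on $\X_0$, which extends uniquely
to every $\X_n$. Through the inclusion $\ZZ/p\ZZ\subseteq\mathbb G_a$ we obtain compatible classes
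in $H^1(\X_n,\OO)$. The class on $\X_0$ is non-zero, because
$H^1(\X_0,\OO)=\Hom(\Aut(E),\mathbb G_a)$. By Lemma \ref{lem:rees} (b), the finitely generated
$R$-module $H^1(A)$ is non-zero. Since $Z(G)$ is linearly reductive, Lemma \ref{lem:rees} (a) shows
that all closed points of its support lie in $\pi(\Z)$.

Let $\q$ be a minimal prime of this support. By Lemma \ref{lem:codim}, $\dim R_\q\geq3$, and the
preimage of $V(\q)$ has codimension at least $2$ in the smooth stack $\U$. Let $U$ be the punctured
spectrum of $R_\q$ and $\U_U=\U\times_RU$. The codimension bound shows that the restriction map
$H^1(A)_\q\to H^1(\U_U,\OO)$ is injective. The sheaf $R^1\pi_*\OO$ vanishes on $U$, so
\[
0\neq H^1(\U_U,\OO)=H^1(U,\OO)=H^2_\q(R_\q).
\]
Thus $R_\q$ has depth at most $2$ and is not Cohen--Macaulay.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
If $p$ is pretty good, then Theorem \ref{thm:main} (a) applies to both $G$ and $G^\vee$. If it is
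not, then $p$ is bad, or $\pi_1(G)$ or $\pi_1(G^\vee)$ has $p$-torsion. By the list in Section
\ref{sec:primes} and our hypothesis, $p$ is a torsion prime for $G$ or for $G^\vee$. Now apply
Theorem \ref{thm:main} (b) to an ordinary curve of large genus, and use Herpel's theorem.
\end{proof}

\section{Change of base}\label{sec:base}

Finally we turn to Mehta's question on specialization. Let $S$ be a noetherian ring, $G$ a split
reductive group over $S$, and $X\to\Spec S$ a smooth projective curve with geometrically connected
fibres. Charts of $\Bun_G$ are defined as before, with $A$ of finite type over $S$.

\begin{thm}\label{thm:basechange}
Suppose that every positive residue characteristic $p$ of $S$ is good for $G$, and that $\pi_1(G)$
has no $p$-torsion. Then for every chart, $R=A^{\GL_N}$ is flat over $S$, and
\[
R\otimes_SS'=(A\otimes_SS')^{\GL_N}
\]
for every $S$-algebra $S'$. Consequently, the relative moduli space obtained by gluing the schemes
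$\Spec R$ over charts of semistable bundles is flat over $S$, and its formation commutes with
arbitrary base change.
\end{thm}

\begin{proof}
The algebra $A$ is smooth over $S$, so the functor $Q\mapsto A\otimes_SQ$ on $S$-modules is exact.
We claim that $H^i(A\otimes_SQ)=0$ for $i>0$ and all $Q$.

We may assume that $Q$ is finitely generated. It suffices to prove vanishing at each prime $\q$ of
$R$. After localizing $S$, we may assume that $\q$ lies over the maximal ideal $\mathfrak n$ of $S$.
We use induction on the dimension of the support of $Q$. Filtering $Q$, we reduce to $Q=S/\p$ with
$\p$ prime. If $\p=\mathfrak n$, pass to an algebraic closure of the residue field and use Theorem
\ref{thm:local}, or linear reductivity in characteristic zero. Otherwise choose
$t\in\mathfrak n\setminus\p$. By induction $H^i(A\otimes_SQ/tQ)_\q=0$, so multiplication by $t$ is
surjective on $H^i(A\otimes_SQ)_\q$. This module is finitely generated over $R_\q$ by van der
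Kallen's theorem, so it vanishes by Nakayama's lemma.

The functor $Q\mapsto(A\otimes_SQ)^{\GL_N}$ is therefore exact, and it commutes with direct sums.
Hence it equals $R\otimes_S-$. Both assertions follow.
\end{proof}

In particular, let $X$ be a curve over $k$ and let $p$ be as in Theorem \ref{thm:main} (a). For any
lift of $X$ to the Witt vectors of $k$, the special fibre of the relative moduli space is $\M_G(X)$
as a scheme.

\end{document}
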